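\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}

\title[Bounds for averages over surfaces]{Maximal and variation bounds for averages over surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth surface in $\R^3$ whose tangent planes miss the origin, we show that the $L^p$ range of the associated maximal operator is, up to the endpoint, the range obtained by testing on ellipsoids. For $p\le2$ the same holds for the $r$-variation operators with $r>2$.
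\end{abstract}

\maketitle

\section{Introduction}

Given a smooth surface $S\subset\R^3$ with surface measure $\sigma$, and an amplitude $a\in C_c^\infty(S)$, define
\[
A_tf(x)=\int_S f(x-ty)\,a(y)\,d\sigma(y),\qquad t>0.
\]
The associated maximal operator is $Mf=\sup_{t>0}|A_tf|$, and the $r$-variation operator is
\[
V_rAf(x)=\sup_{N}\ \sup_{0<t_1<\dots<t_N}\Big(\sum_{i<N}|A_{t_{i+1}}f(x)-A_{t_i}f(x)|^r\Big)^{1/r}.
\]
We always make the usual \emph{transversality assumption}: no affine tangent plane of $S$ contains the origin. Inequalities are understood as a priori estimates for Schwartz functions.

For the sphere, Stein \cite{St} proved that $M$ is bounded on $L^p$ exactly when $p>3/2$. Variation bounds for spherical means are due to Jones, Seeger and Wright \cite{JSW}. Their endpoint and $L^p\to L^q$ theory was developed by Beltran, Oberlin, Roncal, Seeger and Stovall \cite{BORSS}. These results rest on nonvanishing curvature. The problem of finding the $L^p$ range when the curvature degenerates goes back to Stein, and it is the subject of this paper.

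For $x_0\in S$, let $p_c(x_0)$ be the infimum of those $p$ for which $M$ is bounded on $L^p$ for all amplitudes supported in some neighborhood of $x_0$. Sogge \cite{So} showed that $p_c\le2$ if one principal curvature is nonzero. Convex surfaces of finite type were studied in \cite{NSW,ISS}. Ikromov, Kempe and M\"uller \cite{IKM} proved that $p_c$ equals Varchenko's height $\mathfrak h$ whenever $\mathfrak h\ge2$. If $\mathfrak h<2$ and both principal curvatures vanish, then $p_c=\max\{3/2,\mathfrak h\}$, by Buschenhenke, Dendrinos, Ikromov and M\"uller \cite{BDIM}.

This leaves the points at which exactly one principal curvature vanishes. There the height does not determine $p_c$. Buschenhenke, Ikromov and M\"uller \cite{BIM} found $p_c$ at such points for analytic surfaces outside an exceptional class. They conjectured that $p_c$ is always governed by the contact of $S$ with translates of ellipsoids. Buschenhenke and M\"uller \cite{BM} then settled a prototype from the exceptional class, building on the cone estimates of Guth, Wang and Zhang \cite{GWZ}. To our knowledge the rest of that class, and the general smooth case, have remained open. For recent work on mixed homogeneous surfaces see \cite{BLMW,LW}, and for higher dimensions see \cite{Oh}.

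We express contact with ellipsoids as a testing condition. For a nonempty, relatively compact open set $U\subset S$, put
\[
M_Uf(x)=\sup_{1\le t\le2}\int_U|f(x-ty)|\,d\sigma(y).
\]
We say that $U$ \emph{passes the ellipsoid test at $p$} if
\begin{equation}\label{test}
\|M_U\one_E\|_{L^p}\le C|E|^{1/p}\quad\text{for all ellipsoids $E$ centered at the origin.}
\end{equation}
This is a purely geometric condition, since $M_U\one_E(x)$ is the largest area of $U\cap t^{-1}(x+E)$. It is clearly necessary for $L^p$ boundedness. Our main result is that it is sufficient up to the endpoint. In this form the conjecture of \cite{BIM} therefore holds for all smooth transversal surfaces in $\R^3$.

\begin{theorem}\label{thm:max}
Suppose that $U$ passes the ellipsoid test at $p_0<\infty$, and let $a\in C_c^\infty(U)$. Then $M$ is bounded on $L^p(\R^3)$ for all $p>p_0$. Consequently, for every $x_0\in S$,
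\[
p_c(x_0)=\inf\{p:\text{some neighborhood of $x_0$ passes the ellipsoid test at $p$}\}.
\]
\end{theorem}

For $p_0\ge2$ this follows from \cite{IKM}. The new case is $p_0<2$, where we prove more.

\begin{theorem}\label{thm:var}
Suppose that $U$ passes the ellipsoid test at $p_0<2$, and let $a\in C_c^\infty(U)$. Then $V_rA$ is bounded on $L^p(\R^3)$ for $p_0<p\le2$ and all $r>2$.
\end{theorem}

Since $Mf\le V_rAf+|A_1f|$, the lower limit for $p$ is sharp up to the endpoint. The proof does not use the results of \cite{IKM,BDIM,BIM,BM}, and it requires no analyticity.

The method also yields explicit exponents. Here is the answer for perturbations of developable surfaces.

\begin{corollary}\label{cor:ex}
Let $\phi_0$ be smooth near $0\in\R^2$, with $\phi_0(0)=0$, $\nabla\phi_0(0)=0$, $\partial_2^2\phi_0(0)\ne0$ and $\det D^2\phi_0\equiv0$. Suppose that the image of $\nabla\phi_0$, which is a curve, has contact of finite order $k\ge2$ with its tangent line at the origin. Let $S$ be the graph of $1+\phi_0(u)+u_1^ng(u)$, where $n\ge3$ and $g$ is smooth with $g(0)\neq0$. Then
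\[
p_c\big((0,0,1)\big)=\max\Big\{\frac32,\ \frac{2(nk-n+1)}{nk+k-n+1}\Big\}.
\]
\end{corollary}

The prototype in \cite{BM} corresponds to $\phi_0=u_2^2/(1-u_1)$, for which $k=2$. We leave open what happens at $p=p_c$, and we do not treat non-transversal points.

\subsection*{Overview of the argument}
As in \cite{JSW,BORSS}, the variation bounds are deduced from $L^p\to L^p(L^2)$ estimates at a single frequency $\la$. Suppose first that one principal curvature is nonzero.
\begin{itemize}
\item Stationary phase in one variable leaves a one-dimensional oscillatory integral. We sort its stationary points by the length $\delta$ of the interval on which the phase varies by $O(1)$. For each $\delta$, the relevant frequencies lie near a small number of cones over convex curves. We cut these into \emph{sectors} which are essentially boxes.
\item For one sector, the bound given by interpolation between $L^1$ and $L^2$ is essentially attained on an ellipsoid. Thus \eqref{test} controls it.
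\item Summing over the sectors of a cone costs only $\la^\eps$, provided that the dual exponent is at most $3$. This is the range we need, because \eqref{test} forces $p\ge3/2$. The reason is that the adjoint operator produces functions with a Morrey-type bound, which can be inserted into the trilinear restriction theorem.
\end{itemize}
Points where both curvatures vanish are handled by rescaling.

The relevance of cone estimates to the exceptional class was discovered in \cite{BM}. The trilinear reduction is that of Bourgain and Guth \cite{BG}, which was applied to the cone by Lee and Vargas \cite{LV}. Replacing the surface by Taylor polynomials on small squares is a device also used in \cite{Oh}.

\subsection*{Structure of the paper}
Sectors are defined in \S\ref{sec:prel}, and \S\ref{sec:nec} draws consequences from \eqref{test}. The cone estimate is in \S\ref{sec:cone}. The single-frequency bounds are proved in \S\S\ref{sec:model}--\ref{sec:flat}, and the theorems in \S\ref{sec:global}. Corollary \ref{cor:ex} is proved in \S\ref{sec:ex}.

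\section{Preliminaries}\label{sec:prel}

In $L^p(L^2)$ the inner norm is taken in $t$. We fix a small $\eps>0$, on which implicit constants may depend. We write $X\lessapprox Y$ if $X\lesssim\la^{C\eps}Y$ with an absolute constant $C$. Balls are denoted by $\mathbb B(y,s)$.

\subsection{Semialgebraic sets}
All semialgebraic objects below have complexity bounded in terms of $\eps$. We use the following standard facts, which hold uniformly for bounded complexity \cite[Ch.~3, 6, 7]{vdD}.
\begin{itemize}
\item A semialgebraic subset of $\R$ has $O(1)$ components.
\item A bounded planar semialgebraic set is, up to a null set, a disjoint union of $O(1)$ bands between graphs of semialgebraic $C^2$ functions.
\item A semialgebraic function of one variable is $C^2$ and monotone on each of $O(1)$ intervals, off a finite set. Its derivatives are semialgebraic.
\item From each nonempty fiber of a semialgebraic map one can select a point semialgebraically.
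\end{itemize}
Two consequences will be needed.
\begin{enumerate}
\item[(S1)] If $\gamma$ is a semialgebraic map from $X\subset\R$ into a ball of radius $R$, and $|\gamma'|\ge\kappa$ off a finite set, then $|X|\lesssim R/\kappa$.
\item[(S2)] A bounded semialgebraic set $X\subset\R^2$ meets $O(1+\operatorname{diam}X+|X|)$ unit lattice squares.
\end{enumerate}
For (S1), use piecewise monotonicity of the coordinates. For (S2), note that a square meeting $X$ either lies in $X$ or meets $\partial X$, and $\partial X$ consists of $O(1)$ curves of length $O(\operatorname{diam}X)$.

\subsection{Model surfaces}
Let $\la$ be large. A \emph{model surface} is
\[
\Phi(u)=(u,H+\phi(u)),\qquad u\in\mathbb D,\quad 1\le H\le\la^{1/\eps}.
\]
Here $\mathbb D$ is a disc of radius $\approx1$ in a fixed bounded set, $\phi$ has bounded derivatives of all orders, and
\[
|\partial_2^2\phi|\gtrsim1,\qquad |H+\phi-u\cdot\nabla\phi|\gtrsim H.
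\]
Amplitudes have bounded derivatives and are supported in the concentric disc of half the radius. Constants may depend on these bounds, but not on $H$ or $\la$. Given $p$, we let $B$ be the best constant in \eqref{test} for this surface and the measure $du$. Testing on large balls shows that $B\gtrsim1$.

The map $u\mapsto(v,\theta)=(u_1,\partial_2\phi(u))$ is a diffeomorphism with Jacobian of size $\approx1$. Put $\psi(v,\theta)=\phi(u)-\theta u_2$. Then $\psi_\theta=-u_2$ and $\psi_v=\partial_1\phi$. So the surface and its normal are given by
\[
\Psi=(v,\,-\psi_\theta,\,H+\psi-\theta\psi_\theta),\qquad \bn=(-\psi_v,\,-\theta,\,1).
\]

Let $N_0=100/\eps$. We work on one square $Q$ at a time. It has side $\la^{-\eps}$ and meets the support of the amplitude in the $(v,\theta)$ plane. There we replace $\psi$ by a Taylor polynomial of degree $N=N(\eps)$, so that the error is $O(\la^{-N_0})$ in $C^2$ on any fixed dilate of $Q$. From now on $\psi,\Psi,\bn$ refer to this polynomial. Thus $\Psi$ is within $O(\la^{-N_0})$ of the true surface, and
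\begin{equation}\label{normal}
\bn\cdot\Psi_v=\bn\cdot\Psi_\theta=0,\qquad|\bn\cdot\Psi|\approx H.
\end{equation}

\subsection{Sectors}
Let $\la^{-1/2}\lesssim\delta\le\ell\lesssim\la^{-\eps}$, and put
\begin{equation}\label{defh}
h=\la^{\eps-1}\ell\,\delta^{-2},\qquad\text{so that }\la^{-1}\lesssim h\lesssim1.
\end{equation}
Let $c$ be a semialgebraic $C^2$ function on an interval $J_\tau$ of length $\rho$, with graph in $Q$. We call
\[
\tau=\{(v,\theta):\theta\in J_\tau,\ |v-c(\theta)|\le\ell\}
\]
a \emph{sector} if the following two conditions hold.
\begin{enumerate}
\item[(a)] For some $\mu$ we have $\mu\le\max\{|c'|,\ell\}\le2\mu$ on $J_\tau$.
\item[(b)] For some affine function $L$ we have $|\psi_v(v,\theta)-L(\theta)|\lesssim h$ on the doubled set $\{\theta\in J_\tau,\ |v-c(\theta)|\le2\ell\}$.
\end{enumerate}
Define
\[
W=\ell+\mu\rho,\qquad\omega=\ell\rho/W,\qquad m=W(\omega+\la^{-1/2}).
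\]
By (a), the projection of $\tau$ to the $v$-axis has length $\approx W\lesssim\la^{-\eps}$. For fixed $v$, the section of $\tau$ lies in an interval of length $O(\omega)$. Every point of $\tau$ lies on a segment of length $\gtrsim\omega$, parallel to the $\theta$-axis, in the doubled set. The quantity that governs both our upper and our lower bounds is
\begin{equation}\label{defTheta}
\Theta(\tau)=H(\la m)^{2-p}\delta^{2p-2}.
\end{equation}

\section{Necessary conditions}\label{sec:nec}

Near a given point of $S$, a linear change of variables turns $S$ into the graph of $1+\phi(u)$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Such changes preserve \eqref{test}. Suppose that \eqref{test} holds at $p$ near this point.

\subsection{Balls}
If $E=\mathbb B(0,s)$ with $s$ small, then $M_U\one_E\gtrsim s^2$ on a set of measure $\gtrsim1$. Hence $p\ge3/2$.

\subsection{Slabs}
Let $E$ have semiaxes $C,C,Cs$, and take $t=x_3$. This gives
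\begin{equation}\label{slab}
|\{u:|\phi(u)|\le s\}|\lesssim s^{1/p}.
\end{equation}
Suppose that, in some local coordinates, every Taylor monomial of $\phi$ has degree at least $1$ with respect to weights $\kappa_1,\kappa_2>0$. Then $|\phi|\lesssim s$ on a box with sides $s^{\kappa_1},s^{\kappa_2}$, and so
\begin{equation}\label{weights}
\kappa_1+\kappa_2\ge1/p.
\end{equation}
The height $\mathfrak h$ is the supremum of $(\kappa_1+\kappa_2)^{-1}$ over all such coordinates and weights. Thus $\phi$ is of finite type and $\mathfrak h\le p$.

\subsection{Sectors}

\begin{proposition}\label{prop:lower}
Let $1\le p\le2$. Every sector $\tau$ of a model surface satisfies $\Theta(\tau)\lessapprox B^p$.
\end{proposition}

\begin{proof}
\emph{Choice of the ellipsoid.} Put
\[
\omega_0=\min\{\omega,\la^{-1/2}\},\quad w=\min\{\rho,\la^{-1/2}\},\quad\gamma=h/\omega_0,\quad h'=\gamma w.
\]
Then $\omega_0\le w$ and $\gamma\gtrsim\la^{-1/2}$. We also have $h'\lesssim1$. Indeed, $h'=h$ if $\omega\ge\la^{-1/2}$, and otherwise $h'\le h\rho/\omega=\la^{\eps-1}\delta^{-2}W\lesssim1$.

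Let $\tau'$ and $\tau''$ be obtained by thickening $\tau$ in the $\theta$ direction by $w$ and by $\la^{-1/2}$, respectively. Then
\[
|\tau'|\lesssim W(\omega+w),\qquad|\tau''|\approx m.
\]
Write $\Delta=\psi_v-L$. Each point of $\tau$ lies on a $\theta$-segment of length $\approx\omega_0$ on which $|\Delta|\lesssim h$. Since $|\Delta_{\theta\theta}|\lesssim1$, Taylor's formula gives $|\Delta_\theta|\lesssim h/\omega_0+\omega_0\lesssim\gamma$ on $\tau$. Using it once more, we get
\begin{equation}\label{Delta}
|\Delta_\theta|\lesssim\gamma,\qquad|\Delta|\lesssim h'\qquad\text{on }\tau'.
\end{equation}

Fix $\theta_0\in J_\tau$, and define a linear map $Y$ on $\R^3$ by
\[
Y_1=\la h'y_1,\qquad Y_2=\la\rho(y_2+L'y_1),\qquad Y_3=\la(y_3-L(\theta_0)y_1-\theta_0y_2).
\]
Let $E=\{y:|Y(y)|\le1\}$. By (b), $L$ is bounded on $J_\tau$, so $|L'|\rho\lesssim1$. Hence $E$ contains a ball of radius $\approx1/\la$. On $\tau'$ we have
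\begin{equation}\label{nY}
\la\,\bn\cdot y=Y_3-\frac{\theta-\theta_0}{\rho}\,Y_2-\frac{\Delta}{h'}\,Y_1,
\end{equation}
and the coefficients are bounded by \eqref{Delta}.

Moreover,
\begin{equation}\label{thick}
\Psi(\tau'')\subset\Psi(\tau')+CE.
\end{equation}
This is trivial if $w=\la^{-1/2}$. Otherwise $\rho<\la^{-1/2}$. Since $\Psi_\theta=-\psi_{\theta\theta}(0,1,\theta)$, we then have $|Y(\Psi_\theta)|\lesssim\la^{1/2}$ on $\tau''$, which gives \eqref{thick}.

\smallskip
\emph{A covering bound.} We claim that $\Psi(\tau')$ is covered by
\begin{equation}\label{cover}
\mathcal N\lessapprox\la m^2\delta^{-2}
\end{equation}
translates of $E$. Let $X\subset\R^2$ be the image of $\Psi(\tau')$ under $(Y_1,Y_2)$. Along the surface,
\[
Y_1=\la h'v,\qquad\partial_vY_2=-\la\rho\Delta_\theta,\qquad\partial_\theta Y_2=-\la\rho\psi_{\theta\theta}.
\]
Any two points of $\tau'$ are joined in $\tau'$ by a path on which $v$ has variation $O(W)$ and $\theta$ has variation $O(\rho)$. Therefore
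\[
|X|\lesssim\la^2h'\rho\,W(\omega+w),\qquad\operatorname{diam}X\lesssim\la\rho\gamma W+\la\rho^2.
\]

Consider the values taken by $Y_3$ on the part of $\Psi(\tau')$ lying over a fixed unit square. Select one point of $\tau'$ for each such value. By \eqref{normal} and \eqref{nY}, $|dY_3|\lesssim|dY_1|+|dY_2|$ along the resulting curve. By (S1), the values form $O(1)$ intervals of total length $O(1)$. Now (S2) gives
\[
\mathcal N\lesssim1+\la\rho^2+\la\rho\gamma W\big(1+\la w(\omega+w)\big).
\]
Both $1+\la w(\omega+w)$ and $\omega/\omega_0$ are $\lesssim1+\la^{1/2}\omega=\la^{1/2}m/W$. Also $\la\rho\gamma=\la^\eps\delta^{-2}W\omega/\omega_0$. So the last term is $\lesssim\la^{1+\eps}m^2\delta^{-2}$. The first two terms obey the same bound, because $m\ge\delta\la^{-1/2}$ and $m\ge\ell\rho\ge\delta\rho$. This proves \eqref{cover}.

\smallskip
\emph{The gain from the supremum.} We claim that for each $x$,
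\begin{equation}\label{time}
|\{t\in[1,2]:x\in t\Psi(\tau')+CE\}|\lesssim(\la H)^{-1}.
\end{equation}
For each such $t$, select $q(t)\in\tau'$ with $y(t)=x-t\Psi(q(t))\in CE$. By \eqref{normal}, $|\bn(q(t))\cdot y'(t)|\approx H$. By \eqref{nY}, the bounded curve $Y(y(t))$ thus has speed $\gtrsim\la H$. Now \eqref{time} follows from (S1).

\smallskip
\emph{Conclusion.} Put $F_t(x)=|\{q\in\tau'':x-t\Psi(q)\in E\}|$. Then $\int F_t\,dx\approx m|E|$. By \eqref{thick}, $F_t$ is supported in $t\Psi(\tau')+CE$, a set of measure $O(\mathcal N|E|)$. H\"older's inequality and \eqref{time} give
\[
m^p\mathcal N^{1-p}|E|\lesssim\int_1^2\!\!\int F_t(x)^p\,dx\,dt\lesssim(\la H)^{-1}\int\sup_tF_t(x)^p\,dx.
\]
The error made in passing to the Taylor polynomial lies well inside $E$. So $\sup_tF_t$ is dominated by the local maximal function of $\one_{2E}$ for the true surface, and the last integral is $\lesssim B^p|E|$. Inserting \eqref{cover} finishes the proof.
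\end{proof}

\section{An $L^3$ estimate for cones}\label{sec:cone}

Define the translation invariant norm
\[
\|F\|_*=\sup_{y\in\R^3,\ s>0}\Big(s^{-2}\int_{\mathbb B(y,s)}|F|^2\Big)^{1/2}.
\]
If $\widehat F$ is supported in $\mathbb B(0,C\la)$, then $\|F\|_\infty\lesssim\la^{1/2}\|F\|_*$. Hence in this case
\begin{equation}\label{single}
\|F\|_3^3\lesssim\la^{1/2}\|F\|_*\|F\|_2^2.
\end{equation}
We show that for a sum over the sectors of a cone, the norm $\|\cdot\|_*$ of a single sector suffices. Frequencies are written as $\xi=\xi_3(-\eta,-\theta,1)$. Fix an integer $K\ge125^{1/\eps}$.

\begin{lemma}\label{lem:cone}
Let $J\subset[-C,C]$ be divided into $Z\lesssim\la$ intervals $J_\tau$ of length $\rho$, where $Z$ is a power of $K$. Let $b\in C^2(J)$ satisfy $|b|\lesssim1$ and $\Gamma\le|b''|\le2\Gamma$. Suppose that $F=\sum_\tau F_\tau$, where $\widehat{F_\tau}$ is supported in
\[
\{\xi_3\approx\la,\ \theta\in J_\tau,\ |\eta-b(\theta)|\lesssim\Gamma\rho^2\}.
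\]
Then
\[
\|F\|_3^3\lessapprox\la^{1/2}\max_\tau\|F_\tau\|_*\,\|F\|_2^2.
\]
\end{lemma}

We use the theorem of Bennett, Carbery and Tao \cite[Theorem 1.16 and \S2]{BCT} in the following form. Let $S_1,S_2,S_3\subset\R^3$ be compact pieces of surfaces with bounded $C^2$ parametrizations, whose unit normals have determinant bounded away from zero. If $\widehat{F_i}$ is supported in the $O(1/R)$-neighborhood of $S_i$, then
\begin{equation}\label{BCT}
\int_{\mathbb B(y,R)}|F_1F_2F_3|\lesssim R^{\eps-3/2}\prod_{i=1}^3\|F_i\|_2.
\end{equation}
The constant depends only on $\eps$, the $C^2$ bounds and the transversality.

\begin{proof}[Proof of Lemma \ref{lem:cone}]
For a $K$-adic subinterval $I$ of $J$, let $F_I=\sum_{J_\tau\subset I}F_\tau$. At a given point, call a child $I'$ of $I$ significant if $|F_{I'}|$ is at least $1/K$ times the maximum over all children. Either at most four children are significant, or three significant ones are pairwise nonadjacent. Hence
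\[
|F_I|^3\le125\sum_{I'}|F_{I'}|^3+K^6\sum|F_{I_1}F_{I_2}F_{I_3}|,
\]
where the last sum runs over triples of pairwise nonadjacent children. Iterating this inequality loses a factor of at most $Z^\eps$.

The terms $\|F_\tau\|_3^3$ are controlled by \eqref{single}. Intervals of one generation have disjoint frequency supports. So it suffices to show that
\begin{equation}\label{tri}
\int|F_{I_1}F_{I_2}F_{I_3}|\lessapprox\la^{1/2}\max_\tau\|F_\tau\|_*\,\|F_{I_1}\|_2\|F_{I_2}\|_2.
\end{equation}

Let $\theta_I$ be the center of $I$, and let $L_I$ be the tangent line of $b$ at $\theta_I$. Put $R=(|I|/\rho)^2$. Consider the linear map
\[
\mathcal L\xi=\frac{\xi_3}{\la}\Big(1,\ \frac{\theta-\theta_I}{|I|},\ \frac{\eta-L_I(\theta)}{\Gamma|I|^2}\Big).
\]
It sends the frequency support of $F_I$ into the $O(1/R)$-neighborhood of a cone $\{s(1,\vartheta,\tilde b(\vartheta)):s\approx1\}$ with $1\le|\tilde b''|\le2$. The normals $(\vartheta\tilde b'-\tilde b,-\tilde b',1)$ of this cone trace a uniformly convex planar curve. So the parts belonging to $I_1,I_2,I_3$ are transversal, with a constant depending on $K$.

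Since $b$ is bounded, $|b'(\theta_I)||I|+\Gamma|I|^2\lesssim1$. Thus $\|\mathcal L^{-1}\|\lesssim\la$, and the ellipsoid $\mathcal L^{\top}\mathbb B(0,R)$ contains a ball of radius $\approx R/\la$. Cover $\R^3$ by boundedly overlapping translates $\mathcal U$ of this ellipsoid. Let $w_{\mathcal U}$ be Schwartz functions adapted to $\mathcal U$, with $|w_{\mathcal U}|\ge1$ on $\mathcal U$ and with Fourier support in the dual ellipsoid. By \eqref{BCT},
\[
\int_{\mathcal U}|F_{I_1}F_{I_2}F_{I_3}|\lesssim R^\eps|\mathcal U|^{-1/2}\prod_{i=1}^3\|w_{\mathcal U}F_{I_i}\|_2.
\]
Every translate of $\mathcal U$ is covered by balls of radius $\approx R/\la$ with total volume $O(|\mathcal U|)$. Also, $F_{I_3}$ is a sum of at most $R^{1/2}$ functions $F_\tau$. Hence
\[
|\mathcal U|^{-1/2}\|w_{\mathcal U}F_{I_3}\|_2\lesssim(\la/R)^{1/2}\|F_{I_3}\|_*\le\la^{1/2}\max_\tau\|F_\tau\|_*.
\]
Summing in $\mathcal U$ by the Cauchy--Schwarz inequality gives \eqref{tri}.
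\end{proof}

\section{$L^p\to L^p(L^2)$ estimates for model surfaces}\label{sec:model}

Let $\chi\in C_c^\infty((1/2,4))$ and $\beta\in C_c^\infty(\R\setminus\{0\})$. For a model surface with amplitude $a$, put
\[
\cA f(x,t)=\chi(t)\int\big[\beta(D_3/\la)f\big](x-t\Phi(u))\,a(u)\,du.
\]

\begin{proposition}\label{prop:model}
For $3/2\le p<2$,
\[
\|\cA\|_{L^p\to L^p(L^2)}\lessapprox B(\la H)^{-1/2},\qquad\|\cA\|_{L^2\to L^2(L^2)}\lessapprox B(\la H)^{-1/p}.
\]
\end{proposition}

The proof occupies this section. By symmetry we may assume that $\beta$ is supported in $(0,\infty)$.

\subsection{Localization and stationary phase}
The kernel of $\cA$ decays rapidly for $|x|\ge CH$. By translation invariance, it suffices to estimate $\one_{\mathbb B}\cA\one_{\mathbb B}$ for one ball $\mathbb B$ of radius $O(H)$. We may then discard any part of the multiplier whose $L^1(d\xi)$ norm is $O(\la^{10-N_0})$, uniformly in $t$. Such a part has operator norm $O((\la H)^{-2})$, and we call it negligible.

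Integration by parts shows that the region $|(\xi_1,\xi_2)|\ge C\la$ is negligible. In the remaining region we apply stationary phase in $u_2$. We then use a smooth partition of unity in $(v,\theta)$, subordinate to $O(\la^{2\eps})$ squares $Q$, and replace $\psi$ by its Taylor polynomial. This reduces matters to multipliers
\[
\la^{-1/2}\int e^{-it\xi_3(H+\psi(v,\theta)-\eta v)}\,\tilde a(v,\theta,\xi_3/\la,t)\,dv.
\]
Here $\tilde a$ is supported in $\{(v,\theta)\in Q,\ \xi_3\approx\la,\ t\in[1/2,4]\}$, and each derivative of $\tilde a$ costs at most $O(\la^\eps)$.

\subsection{The length of the stationary interval}
Define $G>0$ by
\[
G^{2N!}=\la^{2N!\,\eps}+\sum_{j=2}^N(\la\,\partial_v^j\psi)^{2N!/j}.
\]
The right side is a polynomial in $(v,\theta)$, and $\la^\eps\le G\lesssim\la^{1/2}$. Insert a dyadic partition of unity $\sum_\delta\beta_1(\delta G)$, with $\beta_1$ supported in $[1/2,2]$. There are $O(\log\la)$ terms. On the support of one of them,
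\begin{equation}\label{derivs}
|\la\,\partial_v^j\psi|\lesssim\delta^{-j}\qquad(j\ge2),
\end{equation}
and each $v$-derivative of the amplitude costs $O(1/\delta)$.

Let $\chi_0\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$. We may insert the factor
\[
\chi_1=\chi_0\big(\la^{1-\eps}\delta(\eta-\psi_v)\big).
\]
Indeed, on the support of $1-\chi_1$ the $v$-derivative of the phase is $\gtrsim\la^\eps/\delta$. By \eqref{derivs}, each integration by parts there gains $\la^{-\eps}$.

No further smoothness in $v$ is needed. The function $\beta_1(\delta G)$ is a superposition, with bounded total mass, of characteristic functions of the semialgebraic sets
\[
\Omega=\{(v,\theta)\in Q:1/2\le\delta G\le s\},\qquad s\le2.
\]
So we may replace $\beta_1(\delta G)$ by one such function $\one_\Omega$.

\subsection{Strips and sectors}
Decompose $\Omega$ into $O(1)$ bands $\{c(\theta)<v<c_+(\theta)\}$. For each band put $b(\theta)=\psi_v(c(\theta),\theta)$. By (S1), the set of $\theta$ where $|c'|+|b''|>\la^{3N_0}$ has measure $O(\la^{-N_0})$, and its contribution is negligible. We split the remaining $\theta$ into $O((\log\la)^3)$ intervals $J$, on each of which there are numbers $\ell,\mu,\Gamma$ with
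\begin{gather*}
\ell/2\le\max\{c_+-c,\delta\}\le\ell,\qquad\mu\le\max\{|c'|,\ell\}\le2\mu,\\
\Gamma\le\max\{|b''|,h\}\le2\Gamma.
\end{gather*}
Here $h$ is given by \eqref{defh}. We call the part of the band over $J$ a strip, and we fix one strip.

By \eqref{derivs} and Taylor's formula, $|\psi_{vv}|\lesssim\la^{-1}\delta^{-2}$ on the band and within distance $\delta$ of it in the $v$ direction. Since $\psi_{vv}$ is a polynomial of bounded degree, this bound persists for $|v-c(\theta)|\le2\ell$. Hence
\begin{equation}\label{strip}
|\psi_v(v,\theta)-b(\theta)|\lesssim h\qquad\text{for }\theta\in J,\ |v-c(\theta)|\le2\ell.
\end{equation}

Let $Z$ be the least power of $K$ for which $\rho=|J|/Z$ satisfies $\Gamma\rho^2\le h$. Divide $J$ into $Z$ intervals $J_\tau$ of length $\rho$. On each of them $b$ is within $O(h)$ of an affine function. By \eqref{strip}, the corresponding sets $\tau$ are sectors. They all have the same parameters $W,\omega,m$, and so the same value $\Theta=\Theta(\tau)$.

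If $Z>1$, then $\Gamma\rho^2\approx h$ and $\Gamma>h$. In this case $\Gamma\le|b''|\le2\Gamma$ on $J$, and $Z^2\approx\Gamma|J|^2/h\lesssim\la$.

For fixed $v$, the section of the strip over $J_\tau$ consists of $O(1)$ intervals. We replace its characteristic function by a smooth minorant $\zeta_\tau(v,\cdot)$, which differs from it only within $\la^{-N_0}$ of the endpoints. We can take $\zeta_\tau(v,\cdot)$ to be a sum of $O(\log\la)$ normalized bump functions. The error is negligible. It remains to estimate $\sum_\tau\cA_\tau$, where $\cA_\tau$ has the multiplier
\[
\mathfrak m_\tau(\xi,t)=\la^{-1/2}\int e^{-it\xi_3(H+\psi-\eta v)}\,\tilde a\,\chi_1\,\zeta_\tau\,dv.
\]
By \eqref{strip}, $\mathfrak m_\tau$ is supported in $\{\xi_3\approx\la,\ \theta\in J_\tau,\ |\eta-b(\theta)|\lesssim h\}$.

\subsection{The $L^2$ bound}
Fix $\xi$. We claim that the integrand is supported in a set of $v$ of measure $O(\la^\eps\delta)$. This is trivial if $\delta\approx\la^{-\eps}$. Otherwise, at each point of $\Omega$ some $j\ge2$ satisfies $|\la\partial_v^j\psi|\gtrsim\delta^{-j}$. For each $j$ this holds on $O(1)$ intervals in $v$. On each interval, the elementary sublevel set estimate shows that $|\la(\eta-\psi_v)|\le2\la^\eps/\delta$ only on a set of measure $O(\la^\eps\delta)$. Therefore
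\begin{equation}\label{L2}
\Big\|\sum_\tau\cA_\tau\Big\|_{L^2\to L^2(L^2)}\lessapprox\la^{-1/2}\delta\le\Theta^{1/p}(\la H)^{-1/p}.
\end{equation}
The last inequality follows from $m\ge\delta\la^{-1/2}$.

\subsection{The Morrey bound}
Let $g$ be supported in $\mathbb B\times[1/2,4]$, with $\|g(x,\cdot)\|_{L^2}\le1$ for all $x$. We claim that
\begin{equation}\label{morrey}
\|\cA_\tau^*g\|_*\lessapprox H^{1/2}m.
\end{equation}

For $|z|\lesssim H$ put $g_z(y)=\int|g(y+tz,t)|\,dt$. By the Cauchy--Schwarz inequality,
\[
\int_{\mathbb B(y_0,s)}g_z^2\lesssim\Big|\mathbb B\cap\bigcup_{1/2\le t\le4}\mathbb B(y_0+tz,s)\Big|\lesssim Hs^2.
\]
Thus $\|g_z\|_*\lesssim H^{1/2}$.

Now fix $v$. As in \cite{SSS}, decompose smoothly in $\theta$ into intervals of length $\la^{-1/2}$, centered at points $\theta_\nu$. Only $O(1+\la^{1/2}\omega)$ of them meet the support of $\zeta_\tau(v,\cdot)$. On each of these,
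\[
\xi_3\big(H+\psi(v,\theta)-\eta v\big)=\xi\cdot\Psi(v,\theta_\nu)+\xi_3\,r_\nu(\theta),
\]
where $r_\nu$ is smooth and vanishes to second order at $\theta_\nu$. Use the following linear functions of $\xi$ as coordinates:
\begin{gather*}
\la^{-1}\xi_3,\qquad\la^{-1/2}\xi_3(\theta-\theta_\nu),\\
\la^{-\eps}\delta\,\xi_3\big(\eta-\psi_v(v,\theta_\nu)-\psi_{v\theta}(v,\theta_\nu)(\theta-\theta_\nu)\big).
\end{gather*}
In these coordinates the $\nu$th piece of $e^{-it\xi_3r_\nu}\tilde a\chi_1$ has bounded support and bounded derivatives, uniformly in $t$. The factor $\zeta_\tau$ acts by convolution with a measure of mass $O(\log\la)$.

It follows that the kernel of $\cA_\tau$ is bounded by
\[
\la^{-1/2}\int\sum_\nu k_{v,\nu}\big(x-t\Psi(v,\theta_\nu)\big)\,dv,
\]
where $k_{v,\nu}\ge0$ is independent of $t$ and $\|k_{v,\nu}\|_1\lesssim\log\la$. The variable $v$ ranges over an interval of length $O(W)$. So $|\cA_\tau^*g|$ is bounded by a superposition of translates of functions $g_z$, with total mass
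\[
\lesssim\la^{-1/2}W(1+\la^{1/2}\omega)\log\la=m\log\la.
\]
Minkowski's inequality gives \eqref{morrey}.

\subsection{Conclusion of the proof}
Let $g$ be as above, and supported in $X\times[1/2,4]$. Put $F_\tau=(\la H)^{1/2}\cA_\tau^*g$ and $F=\sum_\tau F_\tau$. By \eqref{L2} and \eqref{morrey},
\[
\|F\|_2^2\lessapprox H\delta^2|X|,\qquad\la^{1/2}\|F_\tau\|_*\lessapprox\la Hm.
\]
Lemma \ref{lem:cone}, or \eqref{single} if $Z=1$, yields $\|F\|_3^3\lessapprox\la Hm\cdot H\delta^2|X|$. Since $q=p'$ lies in $[2,3]$, H\"older's inequality gives
\[
\|F\|_q\lessapprox\big((\la Hm)^{q-2}H\delta^2|X|\big)^{1/q}=\Theta^{1/p}|X|^{1/q}.
\]

Decompose a general $g$ with $\|g\|_{L^q(L^2)}=1$ according to the dyadic size of $\|g(x,\cdot)\|_{L^2}$. Sizes outside $[\la^{-N_0},\la^{N_0}]$ contribute a negligible amount, because the kernels are $O(\la^3)$. There remain $O(\log\la)$ terms. We now use duality and \eqref{L2}, and sum over the squares, the values of $\delta$ and the strips. This gives
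\begin{equation}\label{explicit}
(\la H)^{1/2}\|\cA\|_{L^p\to L^p(L^2)}+(\la H)^{1/p}\|\cA\|_{L^2\to L^2(L^2)}\lessapprox1+\sup_\tau\Theta(\tau)^{1/p},
\end{equation}
where the supremum is over the sectors constructed above. By Proposition \ref{prop:lower}, the right side is $\lessapprox B$. \qed

\section{$L^p\to L^p(L^2)$ estimates for general surfaces}\label{sec:flat}

We return to the surface $S$. Let $P_j$ be the operator with multiplier $\varphi(2^{-j}\xi)$, where $\varphi\in C_c^\infty(\R^3\setminus\{0\})$. Put $\cA_jf(x,t)=\chi(t)A_tP_jf(x)$.

\begin{proposition}\label{prop:single}
Suppose that $U$ passes the ellipsoid test at $p_0<2$, and let $a\in C_c^\infty(U)$. For every $\eps>0$ and $j\ge1$,
\[
\|\cA_j\|_{L^{p_0}\to L^{p_0}(L^2)}\lesssim2^{-j(1/2-\eps)},\qquad\|\cA_j\|_{L^2\to L^2(L^2)}\lesssim2^{-j(1/p_0-\eps)}.
\]
The same bounds hold for $2^{-j}\partial_t\cA_j$.
\end{proposition}

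\begin{proof}
Differentiation in $t$ produces operators of the same kind, with amplitudes $a$ and $y_ia(y)$. So it suffices to treat $\cA_j$. It is also enough to obtain the bounds with $C\eps$ in place of $\eps$. By \S\ref{sec:nec}, we have $p_0\ge3/2$.

By a partition of unity, we may assume that $S$ is the graph of $1+\phi$, with $\phi(0)=0$ and $\nabla\phi(0)=0$, and that $a$ is supported as near to $u=0$ as we wish. The phase is then nonstationary where $|\xi_3|\ll|\xi|$. So we may insert a factor $\beta(2^{-j}D_3)$, at the cost of an error with norm $O(2^{-j})$.

If $D^2\phi(0)\ne0$, a rotation in $u$ gives a model surface with $H=1$, and Proposition \ref{prop:model} applies.

Suppose now that $D^2\phi(0)=0$. We claim that, after a linear change of $u$, there are weights $\kappa_1,\kappa_2>0$ such that
\[
\phi_s(u):=s^{-1}\phi(s^{\kappa_1}u_1,s^{\kappa_2}u_2)\to\phi_\circ(u)\quad\text{in }C^\infty_{\rm loc}\text{ as }s\to0,
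\]
where $D^2\phi_\circ\neq0$ away from the origin. By \eqref{weights}, the weights $(1/4,1/4)$ and $(1/6,1/3)$ are excluded. The first exclusion shows that the cubic part of $\phi$ is nonzero.
\begin{itemize}
\item If the cubic part is not the cube of a linear form, take it as $\phi_\circ$, with $\kappa_1=\kappa_2=1/3$.
\item Otherwise we may assume that it is $u_2^3$. By the second exclusion, one of the monomials $u_1^4$, $u_1^3u_2$, $u_1^5$ occurs in $\phi$. Let $\phi_\circ$ be $u_2^3$ plus the first of these terms that occurs. Take $\kappa_2=1/3$, and $\kappa_1=1/4$, $2/9$ or $1/5$, respectively.
\end{itemize}
In each case all other Taylor monomials have weighted degree greater than $1$. This proves the claim.

Put $\kappa=\kappa_1+\kappa_2$. Using these dilations, split $a$ into dyadic annular pieces at scales $2^{-j(1-\eps)}\le s\ll1$, and one central piece.

Conjugate an annular piece by the linear map $\operatorname{diag}(s^{\kappa_1},s^{\kappa_2},s)$. It becomes $s^\kappa$ times an average over the surface $(u,s^{-1}+\phi_s(u))$, with $|u|\approx1$. After a bounded partition of unity and rotations in $u$, this is a model surface with
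\[
H=s^{-1},\qquad\la=2^js\ge2^{j\eps},\qquad B\lesssim s^{-\kappa}.
\]
The bound for $B$ holds because linear maps preserve the class of ellipsoids. Since $\la H=2^j$, Proposition \ref{prop:model} gives the required estimates. There are $O(j)$ annular pieces.

On the central piece $|\phi|\lesssim2^{-j(1-\eps)}$. By \eqref{slab}, it has mass $m_0\lesssim2^{-j(1-\eps)/p_0}$. Its $L^2\to L^2(L^2)$ norm is $O(m_0)$, as required. For $|z|\approx1$, the function $2^{3j}(1+2^j|x-tz|)^{-10}$ on $\R^3\times[1/2,4]$ has $L^1(L^2)$ norm $O(2^{j/2})$. So the $L^1\to L^1(L^2)$ norm of the central piece is $O(2^{j/2}m_0)$. By interpolation, its $L^{p_0}\to L^{p_0}(L^2)$ norm is $O(2^{j(1/p_0-1/2)}m_0)=O(2^{-j(1/2-\eps)})$.
\end{proof}

\section{The global maximal and variation operators}\label{sec:global}

Let $\chi=1$ on $[1,2]$, and let the $P_j$, $j\in\mathbb Z$, form a Littlewood--Paley decomposition. Define
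\[
\cA_j^kf(x,t)=\chi(t)A_{2^kt}P_{j-k}f(x),\qquad\mathcal G_jf(x)=\Big(\sum_{k\in\mathbb Z}\|\cA_j^kf(x,\cdot)\|_{L^2}^2\Big)^{1/2}.
\]
Let $\mathcal G_j'$ be defined in the same way with $2^{-j}\partial_t\cA_j^k$. The next lemma is a Calder\'on--Zygmund argument of the type found in \cite{Ca,Se}.

\begin{lemma}\label{lem:global}
Suppose that the conclusion of Proposition \ref{prop:single} holds, and let $p_0<p\le2$. Then for some $c>0$ and all $j\ge1$,
\[
\|\mathcal G_jf\|_p+\|\mathcal G_j'f\|_p\lesssim2^{-j(1/2+c)}\|f\|_p.
\]
\end{lemma}

\begin{proof}
We treat $\mathcal G_j$, as the proof for $\mathcal G_j'$ is the same. By scaling and almost orthogonality, $\|\mathcal G_j\|_{L^2\to L^2}\lesssim2^{-j(1/p_0-\eps)}$. Since $1/p_0>1/2$ and $\eps$ is arbitrary, it suffices by Marcinkiewicz interpolation to prove a weak type $(p_0,p_0)$ bound with constant $D_j=2^{-j(1/2-2\eps)}$.

Given $\alpha>0$, apply the Calder\'on--Zygmund decomposition to $|f|^{p_0}$ at height $\alpha^{p_0}$. This gives $f=g+\sum_Qb_Q$, where $b_Q$ is supported in the cube $Q$, has mean zero, and satisfies $\|b_Q\|_{p_0}^{p_0}\lesssim\alpha^{p_0}|Q|$. Moreover,
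\[
\sum_Q|Q|\lesssim\alpha^{-p_0}\|f\|_{p_0}^{p_0},\qquad\|g\|_2^2\lesssim\alpha^{2-p_0}\|f\|_{p_0}^{p_0}.
\]
The function $g$ is handled by the $L^2$ bound.

The $L^2$-valued kernel $K_j$ of $\cA_j$ satisfies
\[
\int_{|x|\ge Cs}|K_j|\lesssim(2^js)^{-1}\quad(s\ge1),\qquad\int|\nabla K_j|\lesssim2^{4j}.
\]
Let $Q$ have side $2^l$. The terms $\cA_j^kb_Q$ with $k\le l$ or $k>l+5j$ then have total $L^1(L^2)$ norm $O(2^{-j}\alpha|Q|)$ outside a fixed dilate of $Q$. Since $2^{-j}\le D_j$, they are handled by Chebyshev's inequality.

For the other terms, let $b_l$ be the sum of the $b_Q$ with side $2^l$. Fix $1\le i\le5j$. Since $\ell^{p_0}\subset\ell^2$,
\begin{align*}
\Big\|\Big(\sum_k\|\cA_j^kb_{k-i}\|_{L^2}^2\Big)^{1/2}\Big\|_{p_0}
&\le\Big(\sum_k\|\cA_j^kb_{k-i}\|_{L^{p_0}(L^2)}^{p_0}\Big)^{1/p_0}\\
&\lesssim2^{-j(1/2-\eps)}\|f\|_{p_0}.
\end{align*}
The sum over $i$ costs a factor $5j$. This proves the weak type bound.
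\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
As in \cite{JSW}, $V_rAf$ is dominated by the $r$-variation of the sequence $(A_{2^k}f)_{k\in\mathbb Z}$ together with the short variation
\[
\Big(\sum_k|A_tf|_{V_2([2^k,2^{k+1}])}^2\Big)^{1/2}.
\]
By \S\ref{sec:nec} the surface is of finite type. So the Fourier transform of $a\,d\sigma$ has power decay \cite[Ch.~VIII]{St93}. For compactly supported measures with such decay, the dyadic $r$-variation is bounded on $L^p$ for $1<p<\infty$ and $r>2$, by \cite[Theorem 1.1]{JSW}.

In the $k$th term of the short variation, write $f=\sum_{j\le0}P_{j-k}f+\sum_{j\ge1}P_{j-k}f$. For the first part, bound the variation by the $L^2$ norm of the $t$-derivative. This leads to a square function with mean zero Schwartz kernels, which is bounded on $L^p$ for $1<p<\infty$; compare \cite[\S7]{BORSS}.

For $j\ge1$ we use the inequality
\[
|F|_{V_2}\lesssim2^{j/2}\|F\|_2+2^{-j/2}\|F'\|_2,
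\]
a consequence of the embedding $B^{1/2}_{2,1}\hookrightarrow V_2$ (see \cite[\S2.1]{BORSS}). It bounds the $j$th part of the short variation by $2^{j/2}(\mathcal G_jf+\mathcal G_j'f)$. By Lemma \ref{lem:global}, these terms are summable in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
For $p_0<2$, use Theorem \ref{thm:var}, the inequality $Mf\le V_rAf+|A_1f|$, and interpolation with $L^\infty$.

For $p_0\ge2$, we saw in \S\ref{sec:nec} that every point of $U$ is of finite type and has height $\mathfrak h\le p_0$. The main theorem of \cite{IKM} states that, for amplitudes supported near a transversal point of finite type, $M$ is bounded on $L^p$ when $p>\max\{\mathfrak h,2\}$. A partition of unity completes the proof of boundedness.

The formula for $p_c$ follows because \eqref{test} is necessary.
\end{proof}

\section{Perturbations of developable surfaces}\label{sec:ex}

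\begin{proof}[Proof of Corollary \ref{cor:ex}]
Near the origin, $S$ is a model surface with $H=1$. In general $\psi_{vv}=\det D^2\phi/\partial_2^2\phi$. So the partial Legendre transform of $\phi_0$ is affine in $v$. Before Taylor approximation, we therefore have
\[
\psi=a_0(\theta)+vb_0(\theta)+v^n\tilde g(v,\theta),\qquad\tilde g(0)\ne0,
\]
where $b_0''$ vanishes to order exactly $k-2$ at $0$. Put
\[
e(p)=p\Big(n+1-\frac{n-1}k\Big)-2n+\frac{2(n-1)}k.
\]
The exponent in the corollary is the least $p\ge3/2$ with $e(p)\ge0$. It is smaller than $2$.

\emph{Upper bound.} Consider a sector from \S\ref{sec:model}, and define $\ell_0$ by $\la\ell_0^{n-2}\delta^2=1$. We have $G\gtrsim(\la|v|^{n-2})^{1/2}+\la^{1/n}$. Hence $\delta\lesssim\la^{-1/n}\lesssim\ell_0\lesssim1$, and the sector lies in $\{|v|\lesssim\ell_0\}$.

By condition (b), $b_0$ is within $O(\la^\eps\ell_0^{n-1})$ of an affine function on $J_\tau$. Since $|b_0^{(k)}|\approx1$, this forces $\rho\lessapprox\ell_0^{(n-1)/k}$. Also $\la^{-1/2}\lesssim\ell_0^{n/2}$. Thus $m\lessapprox\ell_0^{1+(n-1)/k}$, and
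\[
\Theta(\tau)\lessapprox(\la\ell_0^n)^{3-2p}\,\ell_0^{e(p)}.
\]
This is $\lessapprox1$ if $p\ge3/2$ and $e(p)\ge0$. By \eqref{explicit}, the conclusion of Proposition \ref{prop:single} holds at the stated exponent. The argument of \S\ref{sec:global} then gives boundedness for all larger $p$.

\emph{Lower bound.} Take $c=0$, $\delta=\ell=\la^{-1/n}$ and $J_\tau=[0,\ell^{(n-1)/k}]$. For small $\eps$ this is a sector, and $\Theta(\tau)\approx\ell^{e(p)}$. If $e(p)<0$, Proposition \ref{prop:lower} shows that the ellipsoid test fails at $p$ in every neighborhood of the point. It also fails for $p<3/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BORSS} D. Beltran, R. Oberlin, L. Roncal, A. Seeger and B. Stovall, \emph{Variation bounds for spherical averages}, Math. Ann. 382 (2022), 459--512.
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
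\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{BDIM} S. Buschenhenke, S. Dendrinos, I. A. Ikromov and D. M\"uller, \emph{Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part I}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{BIM} S. Buschenhenke, I. A. Ikromov and D. M\"uller, \emph{Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part II. A geometric conjecture and its proof for generic 2-surfaces}, arXiv:2209.07352.
\bibitem{BLMW} S. Buschenhenke, W. Li, D. M\"uller and H. Wang, \emph{$L^p$-estimates for maximal averages along mixed homogeneous hypersurfaces in $\R^3$}, arXiv:2608.22012.
\bibitem{BM} S. Buschenhenke and D. M\"uller, \emph{$L^p$-estimates for FIO-cone multipliers}, preprint.
\bibitem{Ca} A. Carbery, \emph{Variants of the Calder\'on--Zygmund theory for $L^p$-spaces}, Rev. Mat. Iberoamericana 2 (1986).
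\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020).
\bibitem{IKM} I. A. Ikromov, M. Kempe and D. M\"uller, \emph{Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. 204 (2010).
\bibitem{ISS} A. Iosevich, E. Sawyer and A. Seeger, \emph{On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. 79 (1999).
\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{LV} S. Lee and A. Vargas, \emph{On the cone multiplier in $\R^3$}, J. Funct. Anal. 263 (2012).
\bibitem{LW} W. Li and H. Wang, \emph{$L^p(\R^3)$-estimates for maximal averages along mixed homogeneous hypersurfaces with vanishing Hessian}, arXiv:2611.19399.
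\bibitem{NSW} A. Nagel, A. Seeger and S. Wainger, \emph{Averages over convex hypersurfaces}, Amer. J. Math. 115 (1993).
\bibitem{Oh} S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv:2501.00858.
\bibitem{Se} A. Seeger, \emph{Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. 308 (1988).
\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991).
\bibitem{So} C. D. Sogge, \emph{Maximal operators associated to hypersurfaces with one nonvanishing principal curvature}, in: Fourier analysis and partial differential equations, CRC Press, 1995.
\bibitem{St} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).
\bibitem{St93} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.
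\end{thebibliography}

\end{document}
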